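\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hm}{{\mathcal H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\jac}{{\mathbf J}}
\newcommand{\Wloc}{W^{1,2}_{\rm loc}}
\newcommand{\apmd}{\operatorname{ap\,md}}
\DeclareMathOperator{\MOD}{mod}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Canonical parametrizations of surfaces of finite area]{Canonical parametrizations of all metric discs and spheres of finite area}
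\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every metric disc or sphere of finite Hausdorff $2$-measure, marked by three points, has a canonical parametrization: exactly one of its energy minimizing parametrizations has a critical set of maximal area. We deduce that energy minimizers are unique up to conformal maps if and only if the surface is reciprocal. This determines the exact range of validity of a theorem of Lytchak and Wenger. The main tool is a construction of harmonic coordinates on such surfaces.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

The Riemann mapping theorem has two halves. A smooth disc has a conformal parametrization, and this parametrization is determined by its values at three boundary points. For metric surfaces the first half is by now known in great generality. This paper is about the second half.

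Lytchak and Wenger \cite[Theorem 1.1]{LW20} considered geodesic metric discs with rectifiable boundary which are Ahlfors $2$-regular and linearly locally connected. They proved that such a disc has a parametrization of least energy, and that it is quasisymmetric and unique up to a conformal diffeomorphism. Their analogous result for spheres is a canonical version of the Bonk--Kleiner theorem \cite{BK02}; see \cite{FM22} for other compact surfaces. Rajala \cite{Raj17} characterized the surfaces with a quasiconformal parametrization by a condition called reciprocity, and Ikonen \cite{Iko22} constructed isothermal coordinates on them. Following work on length surfaces \cite{MW25}, \cite{NR23}, Ntalampekos and Romney \cite{NR22} proved that finite area alone gives a weakly quasiconformal parametrization; see also \cite{MVW25} for a variational approach. In this generality uniqueness is lost. Indeed, for discs with a quadratic isoperimetric inequality, Creutz and Romney \cite[Corollary 1.5 and Example 6.2]{CR23} showed that uniqueness fails whenever some energy minimizer is not injective, and that it can fail even if there is a homeomorphic minimizer.

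Here we restore uniqueness for every disc and sphere of finite area by a second extremal condition, and we determine exactly when this condition is superfluous.

Let $\Delta\subset\C$ be a closed equilateral triangle. Throughout, $M$ denotes either $\Delta$ or the sphere obtained by doubling $\Delta$ along its boundary. Thus $M$ is conformally equivalent to the closed unit disc $\overline D$ or to $S^2$. We denote its vertices by $a_1,a_2,a_3$ and the area of $A\subset M$ by $|A|$. For a metric space $X$ homeomorphic to $M$, let $\Lambda(X)$ be the set of Sobolev maps $u\in N^{1,2}(M,X)$ which are uniform limits of homeomorphisms. An \emph{energy minimizer} is an element of $\Lambda(X)$ of least Reshetnyak energy $E_+^2(u)=\int_M g_u^2$, where $g_u$ is the minimal weak upper gradient. The \emph{critical set} of $u$ is $Z(u):=\{g_u=0\}$.

A \emph{marking} of $X$ consists of three distinct points $p_1,p_2,p_3$, which lie on $\partial X$ if $X$ is a disc, together with an orientation if $X$ is a sphere. We call $u\in\Lambda(X)$ \emph{normalized} if $u(a_i)=p_i$ and, for spheres, $u$ has degree one. Conformal diffeomorphisms are allowed to reverse orientation, so every $u\in\Lambda(X)$ can be normalized by precomposing with one.

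\begin{thm}\label{thm:canonical}
Let $X$ be a marked metric space homeomorphic to $M$ with $\hm^2(X)<\infty$. Among the normalized energy minimizers $u\in\Lambda(X)$ there is exactly one for which $|Z(u)|$ is maximal.
\end{thm}

We denote this map by $u_X$. The space $X$ need not be geodesic, doubling or linearly locally connected, and $\partial X$ may have infinite length or even positive area. The map $u_X$ detects whether energy alone gives uniqueness.

\begin{thm}\label{thm:unique}
For $X$ as in Theorem~\ref{thm:canonical} the following are equivalent:
\begin{enumerate}
\item Any two energy minimizers differ by a conformal diffeomorphism of $M$.
\item $|Z(u_X)|=0$.
\item There is a quasiconformal homeomorphism from $M$ to $X$.
\item Every energy minimizer is a quasiconformal homeomorphism.
\end{enumerate}
\end{thm}

By \cite{Raj17}, \cite{NR22}, condition (iii) says that $X$ is reciprocal. That (iii) implies the other conditions is essentially known. The point of the theorem is that uniqueness forces reciprocity. We also obtain the exact class of spaces for which the whole conclusion of the Lytchak--Wenger theorem holds.

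\begin{cor}\label{cor:qs}
Let $X$ be as in Theorem~\ref{thm:canonical}. All energy minimizers are quasisymmetric homeomorphisms if and only if $X$ is both quasisymmetrically and quasiconformally equivalent to $M$. In this case the energy minimizer is unique up to a conformal diffeomorphism.
\end{cor}

The main ingredient in the proofs is a system of harmonic coordinates. We view $M$ as the quotient of $\C$ by a crystallographic group and unfold $X$ in the same way to a topological plane $Y$. Among equivariant maps $Y\to\C$ there is a unique map $\Psi$ of least Dirichlet energy. Theorem~\ref{thm:coordinates} shows that $\Psi$ is always a homeomorphism and that smooth functions of $\Psi$ are dense in the natural Sobolev space. If $e\geq1$ denotes the mean energy of $\Psi$, then every normalized energy minimizer satisfies
\begin{equation}\label{eq:bound}
|Z(u)|\leq \frac{e-1}{e+1}\cdot|M|.
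\end{equation}
Harmonicity of $\Psi$ gives rise to a convex function, from which we build the only map attaining this bound. The construction also yields:

\begin{thm}\label{thm:factor}
For $X$ as in Theorem~\ref{thm:canonical} we have $u_X=h\circ r$, where $h\in N^{1,1}(M,X)$ is a homeomorphism and $r\colon M\to M$ is Lipschitz. If $M=\Delta$ then $r$ is the gradient of a convex function and all fibers of $u_X$ are convex.
\end{thm}

In particular, every metric disc or sphere of finite area is the image of $M$ under a Sobolev \emph{homeomorphism}. There need not be one in $N^{1,2}(M,X)$, as the Courant--Lebesgue lemma shows for a disc in which a smaller disc is collapsed to a point. Note that for non-reciprocal $X$ we do not claim that the maps $u_X$ belonging to different markings differ by conformal diffeomorphisms.

Our approach has several classical models. For planar domains, Schiffer \cite{Sch43} showed that the mean of the two parallel slit maps is the normalized conformal embedding which omits the largest area, and Ahlfors and Beurling \cite{AB50} characterized the domains for which this area is zero. Theorems~\ref{thm:canonical} and~\ref{thm:unique} are metric counterparts of these results. For metrics given by planar weights, a link between reciprocity and \cite{AB50} was found in \cite{IR22}. Inequality \eqref{eq:bound} has the form of the Hashin--Shtrikman bound \cite{HS62}, whose equality case is related to convex potentials \cite{LJL07}. Injectivity of periodic or equivariant harmonic maps is known for uniformly elliptic equations \cite{AN01} and for graphs \cite{AL15}. The passage from a convex potential to conformal coordinates is Lewy's transformation \cite{Lew37}; see \cite{BCLR25} for a discrete relative. In our setting there is neither an ellipticity bound nor a combinatorial structure, and the main work lies in doing without them.

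The paper is organized as follows. Section~\ref{sec:prelim} contains facts about maps of the plane. In Section~\ref{sec:Sobolev} we show that all energy minimizers induce the same Dirichlet form. The map $\Psi$ is constructed in Section~\ref{sec:harmonic} and shown to be a coordinate system in Section~\ref{sec:coordinates}. The results above are proved in Section~\ref{sec:proofs}. The appendix adapts an argument of Meier and Rajala to surfaces with boundary.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions and notations}
From now on $X$ is as in Theorem~\ref{thm:canonical}. The modulus $\MOD$ of a curve family is the $2$-modulus with respect to $\hm^2$. A homeomorphism $u$ is quasiconformal if $K^{-1}\MOD(\Gamma)\leq\MOD(u\circ\Gamma)\leq K\MOD(\Gamma)$ for some $K$ and all curve families $\Gamma$. We refer to \cite{HKST15} for modulus and upper gradients, and to \cite{AIM09} for quasisymmetric maps and planar quasiconformal theory.

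A continuous map is monotone if its fibers are connected. A continuous map $H\colon\C\to\C$ with $H-\id$ bounded is proper, surjective and of degree one. If it is also monotone then preimages of connected sets are connected. We write $H_1,H_2$ for the components of $H$, $J_H$ for its Jacobian, and $H_\#$ for the push-forward of measures. The cofactor matrix of $A$ is $\cof A$, so that $\cof A\cdot A^T=\det A\cdot I$. The Jacobian of $(F,G)$ is also written $dF\wedge dG$.

\subsection{Sobolev maps of the plane}
We use the following standard facts, in which $H\in\Wloc(\C,\C)$ is continuous.

\begin{itemize}
\item[(S1)] A sequence of continuous functions converging in $\Wloc$ has a subsequence which converges uniformly on almost every circle around a given point, and locally uniformly on almost every horizontal and vertical line.
\item[(S2)] $J_H=0$ almost everywhere on the $H$-preimage of a null set, and $\nabla H_1=0$ almost everywhere on the $H_1$-preimage of a null set. If $W$ is bounded and open and $\psi\in C_c(\C\setminus H(\partial W))$ then $\int_W\psi(H)J_H\,dz=\int\psi(y)\deg(H,W,y)\,dy$.
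\item[(S3)] Around almost every $z$ with $J_H(z)\neq0$ there are arbitrarily small circles whose images avoid $H(z)$ and have winding number $\operatorname{sign}J_H(z)$ around $H(z)$.
\item[(S4)] Let $G_n\to G$ in $W^{1,2}$ and let $G'\in W^{1,2}$ satisfy $|G-G'|\leq\delta$. Let $\chi\in C_c^\infty(\R)$ satisfy $|\chi|\leq 2\delta$ and $\chi(t)=t$ on $[-\delta,\delta]$. Then the functions $G'+\chi(G_n-G')$ converge to $G$ in $W^{1,2}$ and differ from $G$ by at most $3\delta$.
\end{itemize}
The degree formula follows by mollification. Fact (S3) follows from (S1), because at almost every point the rescalings of $H$ converge to its differential in $\Wloc$.

\begin{lem}\label{lem:inverse}
Let $H\in\Wloc(\C,\C)$ be continuous and monotone, with $H-\id$ bounded and $J_H\geq0$. There is a Borel set $P_H$, of full measure in $\{J_H>0\}$, such that $H^{-1}(H(z))=\{z\}$ for $z\in P_H$. Moreover, $H_\#(J_H\,dz)=dy$, so $H^{-1}$ is defined on the set $H(P_H)$ of full measure. For locally bounded $F\in\Wloc(\C)$ we have, as distributions,
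\begin{equation}\label{eq:inverse}
\nabla(F\circ H^{-1})=H_\#(\cof DH\cdot\nabla F\,dz).
\end{equation}
\end{lem}

\begin{proof}
The first claim follows from (S3), since fibers are connected, and the second from (S2). For $\psi\in C_c^\infty(\C)$ the function $F\psi(H)\in W^{1,2}$ has compact support, so $\int d(F\psi(H))\wedge dH_2=0$. Hence
$$\int (F\circ H^{-1})\,\partial_1\psi\,dy=\int F\,d(\psi(H))\wedge dH_2=-\int\psi(H)\,dF\wedge dH_2.$$
This is the first component of \eqref{eq:inverse}. The second is analogous.
\end{proof}

\subsection{Topological preliminaries}
Let $\cK$ be the set of continuous maps $H\colon\C\to\C$ such that $H-\id$ is bounded and the preimage of every open half-plane is connected. We equip $\cK$ with the uniform distance. The next lemma replaces the Rad\'o--Kneser--Choquet theorem and Rad\'o's gradient bound for saddle surfaces.

\begin{lem}\label{lem:halfplanes}
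Let $H\in\cK$.
\begin{enumerate}
\item $H$ is monotone. If $H\in\Wloc$ then $J_H\geq0$ almost everywhere.
\item Let $G\colon\C\to\R$ be bounded and continuous and let $\varepsilon>0$. If $H+sG\in\cK$ for all $s\in\C$ with $|s|=\varepsilon$, then $\varepsilon|G(a)-G(b)|\leq|H(a)-H(b)|$ for all $a,b\in\C$.
\end{enumerate}
\end{lem}

\begin{proof}
We construct a continuous real function $\vartheta$ on $\{(H,a,b)\in\cK\times\C^2: H(a)\neq H(b)\}$ which is an argument of $(H(b)-H(a))/(b-a)$. Given such a triple, let $\xi$ be the unit vector in the direction of $H(b)-H(a)$ and put $k(z):=\operatorname{Re}\big(\bar\xi\,(H(z)-H(a))\big)$. The domain $W:=\{k>0\}$ is simply connected. Indeed, if $k\geq t>0$ on a Jordan curve, then the connected and unbounded set $\{k<t\}$ lies outside this curve. Moreover, $W$ omits $a$ and contains $b$ as well as $a+t\xi$ for all $t>2\|H-\id\|_\infty$. Let $\vartheta(H,a,b)$ be the increment of $\arg(z-a)$ along a path in $W$ from $b$ to such a point $a+t\xi$. It depends neither on the path nor on $t$. It is continuous, since a neighborhood of the path remains in $W$ under small changes of $(H,a,b)$.

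Let $K=H^{-1}(y)$ and $a\in K$. The function $\vartheta(H,a,\cdot)$ shows that every loop in $\C\setminus K$ winds around $a$ as often as its image winds around $y$. In particular, it winds equally often around all points of the compact set $K$. Hence $K$ is connected. Together with (S3) we also get $J_H\geq0$. This proves (i).

If (ii) failed for $a,b$, then the loop $s\mapsto H(b)-H(a)+s(G(b)-G(a))$, $|s|=\varepsilon$, would wind once around $0$. But it has the continuous argument $\vartheta(H+sG,a,b)+\arg(b-a)$.
\end{proof}

\subsection{Unfolding}
If $M=\Delta$, let $\cG$ be the group generated by the reflections in the sides of $\Delta$. If $M$ is the double, let $\cG$ be the orientation preserving subgroup of this group. Then $M=\C/\cG$, and we denote the projection by $q$. A function is called \emph{periodic} if it is invariant under the lattice of translations in $\cG$, and $\langle F\rangle$ denotes the mean of a periodic function. A map is \emph{equivariant} if it commutes with $\cG$. Since $\cG$ contains rotations of order three about the vertices of $\Delta$, equivariant maps fix these vertices. Moreover, two equivariant maps which differ by a constant are equal.

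We identify $X$ with $M$ as a topological space in such a way that $p_i=a_i$ and orientations agree. Let $Y$ be a second copy of $\C$, with the projection $q\colon Y\to X$.

Every normalized $u\in\Lambda(X)$ has an equivariant monotone lift $\tilde u\colon\C\to Y$. To see this, write $u$ as a uniform limit of orientation preserving homeomorphisms $h_n$. After small corrections they fix the vertices. Each $h_n$ is then isotopic to the identity relative to the vertices, so it lifts to a unique equivariant homeomorphism. A homeomorphism uniformly close to the identity has its lift uniformly close to the identity, as one sees by lifting short segments away from the vertices. Applied to $h_n\circ h_m^{-1}$, this shows that the lifts converge uniformly. Their limit is $\tilde u$.

Let $\cA$ be the set of functions on $Y$ which are locally of the form $g\circ q$ with $g\colon X\to\R$ Lipschitz. This set is $\cG$-invariant and closed under composition with locally Lipschitz functions $\R^k\to\R$. It contains bump functions with arbitrarily small support around each point, and hence arbitrarily fine partitions of unity, also lattice invariant ones. Its $\cG$-invariant elements are the lifts of Lipschitz functions on $X$. For $f\in\cA$ we write
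$$f_u:=f\circ\tilde u\in\Wloc(\C).$$

\section{Sobolev maps with values in metric surfaces}\label{sec:Sobolev}

We recall some facts from \cite{HKST15} and \cite[Section 4]{LW17}. A continuous map $u\colon M\to X$ lies in $N^{1,p}(M,X)$ if and only if the functions $g\circ u$, for $1$-Lipschitz $g\colon X\to\R$, lie in $W^{1,p}$ and their gradients have a common majorant in $L^p$. Let $d_i$ be the distance functions from a dense sequence of points in $X$. The approximate metric derivative of $u\in N^{1,2}(M,X)$ satisfies, almost everywhere,
$$\apmd u_z(\xi)=\sup_i|d(d_i\circ u)_z(\xi)|,\qquad g_u(z)=\max_{|\xi|=1}\apmd u_z(\xi).$$

For a norm $s$ on $\R^2$ let $\jac(s)$ and $\jac^i(s)$ be $\pi$ divided by the area of its unit ball and of its John ellipse, respectively. Both are zero for degenerate semi-norms. Call $s$ isotropic if $s=0$ or if $s$ is a norm whose John ellipse is a round disc. Clearly,
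\begin{equation}\label{eq:John}
\jac(s)\leq\jac^i(s)\leq\max_{|\xi|=1}s(\xi)^2,
\end{equation}
with equality on the right exactly for isotropic $s$. A map $u$ is \emph{infinitesimally isotropic} if $\apmd u_z$ is isotropic almost everywhere. Then, by John's theorem and \cite{LW17b},
\begin{equation}\label{eq:isotropic}
g_u(z)|\xi|\leq\sqrt2\,\apmd u_z(\xi)\qquad\text{and}\qquad g_u(z)^2\leq\tfrac4\pi\,\jac(\apmd u_z).
\end{equation}

We use the following results of Ntalampekos and Romney, see \cite[Theorem 1.4 and Remark 7.2]{NR23} and \cite[Theorem 1.2]{NR22}.

\begin{thm}\label{thm:NR}
A uniform limit of homeomorphisms $u\colon M\to X$ satisfies $\MOD(\Gamma)\leq K\MOD(u\circ\Gamma)$ for all curve families $\Gamma$ if and only if $u\in N^{1,2}(M,X)$ and $g_u^2\leq K\jac(\apmd u)$ almost everywhere. There exists such a map with $K=4/\pi$.
\end{thm}

Let $u\in\Lambda(X)$ be normalized and put $f_i:=d_i\circ q\in\cA$. Let $P_u\subset\C$ be the set where $\apmd(u\circ q)$ is a norm, that is, where the differentials of the $(f_i)_u$ span the cotangent plane. By (S3) we may discard a null set and assume that $P_u$ is Borel and that $\tilde u^{-1}(\tilde u(z))=\{z\}$ for $z\in P_u$. The next proposition should be compared with \cite[Theorem 1.10]{MR26}.

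\begin{prop}\label{prop:transition}
Let $u,v\in\Lambda(X)$ be normalized. After discarding null sets, $\tau:=\tilde v^{-1}\circ\tilde u$ is a bijection from $P_u$ to $P_v$. There is a measurable field $A$ of invertible matrices on $P_u$ such that $\tau_\#(\det A\,dz)$ is Lebesgue measure on $P_v$ and, for every $f\in\cA$,
$$d(f_u)_z=d(f_v)_{\tau(z)}\circ A(z)\quad\text{for almost every $z\in P_u$.}$$
\end{prop}

\begin{proof}
We first show that for $f,g\in\cA$ the measure $m_{f,g}:=\tilde u_\#(df_u\wedge dg_u\,dz)$ does not depend on $u$. Let $k\in\cA$ be non-negative with compact support. The sets $q(\{k=t\})$, $t>0$, have bounded overlap, so all but countably many are $\hm^2$-null. For such $t$ the image of $\{k=t\}$ under $(f,g)$ is a compact null set. Put $O:=\{k>t\}$. Since $\tilde u$ has degree one, (S2) and the product formula for the degree give
$$m_{f,g}(O)=\int\deg((f,g),O,y)\,dy.$$
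Integrating in $t$, we see that $\int k\,dm_{f,g}$ is independent of $u$. Hence so is $m_{f,g}$.

The Jacobians $df_u\wedge dg_u$ vanish almost everywhere outside $P_u$, and $\tilde u$ is injective on $P_u$. The function $\rho_u:=\sum_{i,j}2^{-i-j}|d(f_i)_u\wedge d(f_j)_u|$ is positive on $P_u$ and satisfies
$$\tilde u_\#(\rho_u\,dz)=\sum_{i,j}2^{-i-j}|m_{f_i,f_j}|=\tilde v_\#(\rho_v\,dz).$$
Thus $\tau$ is a bijection up to null sets, and $\lambda:=\rho_u/(\rho_v\circ\tau)$ satisfies $\tau_\#(\lambda\,dz)=dz$ on $P_v$. Comparing densities of $m_{f,g}$ we get
$$df_u\wedge dg_u=\lambda\cdot(df_v\wedge dg_v)\circ\tau$$
almost everywhere on $P_u$. At $z\in P_u$ take the first pair $f_i,f_j$ with non-zero Jacobian, and define $A(z)$ by requiring the asserted formula for these two functions. Then $\det A=\lambda$, and Cramer's rule gives the formula for every $f$.
\end{proof}

\begin{cor}\label{cor:minimizers}
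Energy minimizers exist, and they are precisely the infinitesimally isotropic elements of $\Lambda(X)$. For $f,g\in\cA$ the measure $\tilde u_\#(\nabla f_u\cdot\nabla g_u\,dz)$ is the same for all normalized energy minimizers $u$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:transition}, $\int_M\jac^i(\apmd u)$ is constant on $\Lambda(X)$. By \eqref{eq:John} it is at most $E_+^2(u)$, with equality exactly for infinitesimally isotropic $u$. Such a map exists. Indeed, for the map from Theorem~\ref{thm:NR}, the semi-norm $\apmd u_z$ is either zero or a norm whose John ellipse has uniformly bounded eccentricity. By the measurable Riemann mapping theorem, these ellipses become round after precomposing with a quasiconformal homeomorphism of $M$.

If $u$ and $v$ are infinitesimally isotropic, then $A(z)$ maps John ellipse to John ellipse and is therefore conformal. Moreover, $\nabla f_u=0$ almost everywhere outside $P_u$, and likewise for $v$. The last claim now follows by a change of variables.
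\end{proof}

\section{Harmonic functions on metric surfaces}\label{sec:harmonic}

In this section and the next we fix a normalized energy minimizer $u$. Let $\cV$ be the closure of $\{f_u:f\in\cA\}$ in $\Wloc(\C)$, and let $\cC$ be the set of continuous elements of $\cV$. Gradients of elements of $\cV$ vanish almost everywhere outside $P_u$. Since closed subspaces are weakly closed, $\cC$ is closed under composition with locally Lipschitz functions $\R^k\to\R$.

For a bounded open set $O\subset Y$, let $V(O)$ be the closure in $W^{1,2}(\C)$ of the functions $f_u$ with $f\in\cA$ compactly supported in $O$. It is a Hilbert space under $\int\nabla F\cdot\nabla G$. We call $G\in\cV$ \emph{harmonic in $O$} if $\int\nabla G\cdot\nabla F=0$ for all $F\in V(O)$.

\begin{lem}\label{lem:localize}
Let $G\in\cC$.
\begin{enumerate}
\item $G=g\circ\tilde u$ for a continuous function $g$ on $Y$.
\item If $W\subset\C$ is open and $G\leq t$ on $\partial W$ then $(G-t)_+1_W\in\cC$.
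\item If $O\subset Y$ is bounded and open and $G=0$ outside $\tilde u^{-1}(O)$ then $G\in V(O)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z,z'$ be distinct points of a fiber $K$ of $\tilde u$. The function $G$ is a $\Wloc$-limit of continuous functions which take constant values $c_n$ on $K$. All small circles around $z$ and $z'$ meet the continuum $K$. By (S1) and the continuity of $G$, a subsequence of $(c_n)$ converges to both $G(z)$ and $G(z')$. Since $\tilde u$ is proper, (i) follows.

For $\varepsilon>0$ the sets $\{G\geq t+\varepsilon\}\cap W$ and $\{G\geq t+\varepsilon\}\setminus W$ are closed. By (i) and monotonicity they are unions of fibers, so their images in $Y$ are closed and disjoint. Let $\chi\in\cA$ equal $1$ on the first image and $0$ on the second. Then $(G-t-\varepsilon)_+1_W=\chi_u\cdot(G-t-\varepsilon)_+\in\cC$. Letting $\varepsilon\to0$ gives (ii).

In (iii) we may assume $G\geq0$. Choose $\chi\in\cA$ with compact support in $O$ such that $\chi_u=1$ on $\{G\geq\varepsilon\}$. Multiplying uniformly bounded approximations of $(G-\varepsilon)_+$ by $\chi_u$ shows that $(G-\varepsilon)_+\in V(O)$. Now let $\varepsilon\to0$.
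\end{proof}

We obtain the following \emph{maximum principle}: if $G\in\cC$ is harmonic in $O$, then no component $W$ of $\{G>t\}$ is contained in $\tilde u^{-1}(O)$. Otherwise $(G-t)_+1_W$ would be a non-zero element of $V(O)$ with vanishing gradient.

\begin{lem}\label{lem:continuity}
Let $G\in\cV$ be harmonic in $O$. Then $G$ is continuous on $\Omega:=\tilde u^{-1}(O)$. If, in addition, $\C\setminus\Omega$ is connected and $G-G_0\in V(O)$ for some $G_0\in\cC$, then $G\in\cC$ and $G=G_0$ on $\C\setminus\Omega$.
\end{lem}

\begin{proof}
Choose $G_n\in\cC$ converging to $G$. Under the additional assumptions choose them equal to $G_0$ outside $\Omega$. Let $z\in\Omega$ or, under the additional assumptions, let $z$ be arbitrary. Fix $\varepsilon>0$. By the Courant--Lebesgue lemma and (S1), there are arbitrarily small discs $W$ around $z$ such that a subsequence of $(G_n)$ converges uniformly on $\partial W$ to a function of oscillation less than $\varepsilon$.

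If $z\in\Omega$, take $W\subset\Omega$. If $z\notin\Omega$, take $W$ so small that $G_0$ oscillates by less than $\varepsilon$ on $\overline W$, and note that $\partial W$ meets the connected unbounded set $\C\setminus\Omega$. In both cases there is $t$ such that $t-3\varepsilon\leq G_n\leq t$ on $\partial W\cup(W\setminus\Omega)$ for large $n$ in the subsequence. By Lemma~\ref{lem:localize}, the functions $(G_n-t)_+1_W$ lie in $V(O)$. Hence so does their weak limit $(G-t)_+1_W$. Testing $G$ with it shows that it vanishes. Arguing in the same way for $-G$, we get $t-3\varepsilon\leq G\leq t$ almost everywhere on $W$. If $z\notin\Omega$ then $G_0(z)$ satisfies the same bounds. Both claims follow.
\end{proof}

Let $\cE$ be the affine space of maps $\Theta\colon Y\to\C$ with components in $\cA$ and with $\Theta-\id$ periodic. By partitions of unity, every continuous map $\Theta$ with $\Theta-\id$ periodic is a uniform limit of elements of $\cE$. Define
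$$e:=\inf_{\Theta\in\cE}\tfrac12\big\langle|D(\Theta\circ\tilde u)|^2\big\rangle,$$
where $|\cdot|$ is the Hilbert--Schmidt norm. By Corollary~\ref{cor:minimizers}, $e$ does not depend on $u$.

In the $\Wloc$-closure of $\{\Theta\circ\tilde u:\Theta\in\cE\}$ the infimum is attained by a map $U$, which is unique up to an additive constant. The group $\cG$ acts on the minimizers by $U\mapsto\gamma^{-1}\circ U\circ\gamma$, through a finite quotient. By averaging, there is exactly one equivariant minimizer, and $U$ denotes this map from now on. Periodizing test functions shows that the components of $U$ are harmonic in every bounded open set. By Lemmas~\ref{lem:continuity} and~\ref{lem:localize},
$$U=\Psi\circ\tilde u$$
for a continuous equivariant map $\Psi\colon Y\to\C$.

\begin{lem}\label{lem:independent}
There are equivariant $\Theta_n\in\cE$ such that $\Theta_n\to\Psi$ uniformly and $\Theta_n\circ\tilde u\to U$ in $\Wloc$. The map $\Psi$ and the matrix valued measure $\Sigma:=U_\#(DU\,DU^T\,dz)$ do not depend on $u$.
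\end{lem}

\begin{proof}
The first claim follows from (S4), applied to each component, and averaging. Let $v$ be another normalized energy minimizer. By Corollary~\ref{cor:minimizers}, the maps $\Theta_n\circ\tilde v$ form a minimizing Cauchy sequence for the problem associated with $v$. Their limit $\Psi\circ\tilde v$ is therefore its equivariant minimizer. Applying Corollary~\ref{cor:minimizers} to the components of $\Theta_n$ and passing to the limit, we see that $\tilde u_\#(DU\,DU^T\,dz)$ is independent of $u$. Its push-forward under $\Psi$ is $\Sigma$.
\end{proof}

\begin{lem}\label{lem:U-in-K}
We have $U\in\cK$. In particular, $U$ is monotone and $J_U\geq0$.
\end{lem}

\begin{proof}
Let $\ell\neq0$ be a real linear function and put $G:=\ell\circ U$. Since $G-\ell$ is bounded, one component of $\{G>t\}$ contains a half-plane, and any other component $W$ lies in a strip on which $G$ is bounded. Suppose such a $W$ exists and put $G':=(G-t)_+1_W\in\cC$. Let $\eta_n:=\min\{1,(2-|U|/n)_+\}$. Testing $G$ with $\eta_n^2G'$ and using the periodicity of $DU$ gives
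$$\int\eta_n^2|\nabla G'|^2\leq4\int G'^2|\nabla\eta_n|^2\leq\frac{C}{n^2}\int_{W\cap\{|U|\leq2n\}}|DU|^2\leq\frac{C'}{n}.$$
So $G'$ is constant, which is absurd. The remaining claims follow from Lemma~\ref{lem:halfplanes}.
\end{proof}

\section{Harmonic coordinates}\label{sec:coordinates}

By Lemma~\ref{lem:U-in-K} we may apply Lemma~\ref{lem:inverse} to $U$, which provides the set $P_U$. The aim of this section is:

\begin{thm}\label{thm:coordinates}
The map $\Psi$ is a homeomorphism, and $P_U=P_u$ up to a null set. If $f\in\cA$ has compact support, then $f\circ\Psi^{-1}\in W^{1,1}(\C)$ and there are $\varphi_n\in C_c^\infty(\C)$ such that $\varphi_n\circ U\to f_u$ uniformly and in $W^{1,2}(\C)$.
\end{thm}

The idea is to show that the orthogonal projection onto functions of $U$ is a local operator. For a bounded open set $O\subset\C$ we abbreviate $V[O]:=V(\Psi^{-1}(O))$.

\begin{lem}\label{lem:replacement}
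Let $B\subset\C$ be an open disc and $\varphi\in C_c^\infty(\C)$. Let $G$ be the element of $\varphi\circ U+V[B]$ which is harmonic in $\Psi^{-1}(B)$. Then $G=\psi\circ U$ for a Lipschitz function $\psi$ which agrees with $\varphi$ outside $B$.
\end{lem}

\begin{proof}
The complement of $\Omega:=U^{-1}(B)$ is connected because $U$ is monotone. By Lemma~\ref{lem:continuity}, $G$ is continuous and equals $\varphi\circ U$ outside $\Omega$. Choose $\varepsilon>0$ so small that for $|s|=\varepsilon$ the map $\kappa_s:=\id+s\varphi$ is a diffeomorphism of $\C$ and $\kappa_s(B)$ is convex.

We claim that $H:=U+sG\in\cK$. Let $E$ be an open half-plane. Then $E\setminus\kappa_s(B)$ is connected, hence so is
$$H^{-1}(E)\setminus\Omega=(\kappa_s\circ U)^{-1}(E\setminus\kappa_s(B)).$$
Real linear functions of $H$ are harmonic in $\Psi^{-1}(B)$. By the maximum principle, every component of $H^{-1}(E)$ therefore meets this connected set. This proves the claim. Lemma~\ref{lem:halfplanes} now gives $\varepsilon|G(a)-G(b)|\leq|U(a)-U(b)|$ for all $a,b$, and the lemma follows.
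\end{proof}

Let $f\in\cA$ have compact support and put $F:=f_u$. Choose an open disc $B_0$ containing $\Psi(\operatorname{supp}f)$. Let $V'\subset V[B_0]$ be the closure of $\{\varphi\circ U:\varphi\in C_c^\infty(B_0)\}$. By mollification, $V'$ contains $\psi\circ U$ for every Lipschitz function $\psi$ with compact support in $B_0$. Let $\Pi\colon V[B_0]\to V'$ be the orthogonal projection.

\begin{lem}\label{lem:projection}
We have $\Pi F=F$ almost everywhere on $P_U$.
\end{lem}

\begin{proof}
For a disc $B$ with $\overline B\subset B_0$, let $Q_B$ be the orthogonal projection of $V[B_0]$ onto $V[B]$. Lemma~\ref{lem:replacement} shows that $\id-Q_B$ maps $V'$ into itself. Being self-adjoint, $Q_B$ therefore commutes with $\Pi$. Thus $\Pi$ preserves $V[B]$. If $O\subset B_0$ is open, then $V[O]$ is the closed span of the spaces $V[B]$ with $\overline B\subset O$. This follows from Lemma~\ref{lem:localize}, using a smooth partition of unity composed with $U$. Hence $\Pi$ preserves $V[O]$.

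By \eqref{eq:inverse}, $F\circ U^{-1}$ has bounded variation. Let $\delta>0$. By the Lusin property of such functions \cite[Section 6.6]{EG92}, there are a compact set $C\subset B_0\cap U(P_U)$ with $|B_0\setminus C|<\delta$ and a Lipschitz function $\psi$, compactly supported in $B_0$, such that $F\circ U^{-1}=\psi$ on $C$. Then $F-\psi\circ U\in\cC$ vanishes at every point outside $U^{-1}(B_0\setminus C)$, so it lies in $V[B_0\setminus C]$. The same is then true of its projection $\Pi F-\psi\circ U$. Thus $\Pi F=F$ almost everywhere outside $U^{-1}(B_0\setminus C)$. The integral of $J_U$ over this set is less than $\delta$, and $\delta$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coordinates}]
For $f$ and $F$ as above, choose $\varphi_n\in C_c^\infty(B_0)$ such that $\varphi_n\circ U\to\Pi F$ in $W^{1,2}$ and almost everywhere.

\emph{Step 1: $F\circ U^{-1}\in W^{1,1}$.} For $\varphi\in C_c^\infty(B_0)$ we have
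$$\int|\nabla\varphi|\,dy=\int|\cof DU\cdot\nabla(\varphi\circ U)|\,dz\leq\|DU\|_{L^2(U^{-1}(B_0))}\|\nabla(\varphi\circ U)\|_{L^2}.$$
So $(\varphi_n)$ converges in $W_0^{1,1}(B_0)$. By Lemma~\ref{lem:projection}, the limit is $F\circ U^{-1}$.

\emph{Step 2: $\Psi$ is injective on the preimage of almost every vertical line.} Points of $U(P_U)$ have a single preimage under $\Psi$, and on this set $F\circ U^{-1}=f\circ\Psi^{-1}$. Apply Step~1 to countably many $f$ which separate the points of $Y$. For almost every $t$, all the functions $f\circ\Psi^{-1}$ agree almost everywhere on the line $L=\{y_1=t\}$ with continuous functions. As $\Psi$ is proper, $\Psi^{-1}$ then agrees almost everywhere on $L$ with a continuous map $c\colon L\to Y$, and $\Psi\circ c=\id$.

The map $c$ is a proper embedding with $c-\id$ bounded. Hence $Y\setminus c(L)$ has two components, one containing a left and the other a right half-plane. The sets $\{\Psi_1<t\}$ and $\{\Psi_1>t\}$ are connected by Lemma~\ref{lem:U-in-K}, so they lie in different components. Consequently, any point of $\Psi^{-1}(L)\setminus c(L)$ is a local extremum of $\Psi_1$. A real function on $Y$ has only countably many local extreme values. Thus $\Psi^{-1}(L)=c(L)$ for almost every $t$.

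\emph{Step 3: $DU=0$ almost everywhere outside $P_U$.} By \eqref{eq:inverse} and Step~1, the measure $U_\#(dU_1\wedge dF\,dz)$ is absolutely continuous. Restricting it to the null set $\C\setminus U(P_U)$ gives
$$U_\#(1_{\C\setminus P_U}\,dU_1\wedge dF\,dz)=0.$$
Let $N\subset\R$ be a Borel null set containing the values $t$ excluded in Step~2. By (S2), $dU_1\wedge dF$ vanishes almost everywhere outside $P_u\setminus U_1^{-1}(N)$. On the latter set $U=\Psi\circ\tilde u$ is injective, so there is no cancellation in the push-forward. Hence $dU_1\wedge dF=0$ almost everywhere outside $P_U$. The differentials of countably many such $F$ span the cotangent plane almost everywhere on $P_u$. So $dU_1=0$ almost everywhere on $P_u\setminus P_U$, and hence almost everywhere outside $P_U$. The same argument with horizontal lines applies to $U_2$.

\emph{Step 4: $\Psi$ is injective.} Fix $f$ and pass to a subsequence of $(\varphi_n)$ as in (S1). By Step~3 and Lemma~\ref{lem:projection}, almost every horizontal and vertical line $L$ has the following properties. The map $U|_L$ is locally absolutely continuous, $\varphi_n\circ U$ converges uniformly on $L$ to a function $G_L$, and $G_L=F$ at almost every point where $(U|_L)'\neq0$. Call such lines good. Call a point $z$ of a good line $L$ active if $U|_L$ is not constant in any neighborhood of $z$. By continuity,
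\begin{equation}\label{eq:active}
F(z)=G_L(z)=\lim_{n\to\infty}\varphi_n(U(z))\quad\text{for every active point $z$.}
\end{equation}

Let $K$ be a fiber of $U$ with more than one point. We claim that every open axis-parallel square $Q$ which meets $\partial K$ contains an active point belonging to $K$. Otherwise, $K\cap Q\cap L$ is open and closed in $Q\cap L$ for every good line $L$. The set $K\cap Q$ contains a non-degenerate continuum, so it meets a good line $L$, say a horizontal one. Then $Q\cap L\subset K$. Hence $Q\cap L'\subset K$ for all good vertical lines $L'$, and so $Q\subset K$. This contradiction proves the claim.

By the claim and \eqref{eq:active}, $F$ is constant on $\partial K$. As $f$ was arbitrary, $\tilde u(\partial K)$ is a single point $y$. The set $\tilde u^{-1}(Y\setminus\{y\})$ is connected, unbounded and disjoint from $\partial K$, hence disjoint from $K$. Thus $\tilde u(K)=\{y\}$. This shows that $\Psi$ is injective, and therefore a homeomorphism.

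\emph{Step 5: Conclusion.} Now $F$ is a function of $U$. On a good line $L$, the continuous function $F-G_L$ vanishes on the non-empty closed set of active points and is locally constant elsewhere. So it vanishes identically, and $F=\Pi F=\lim\varphi_n\circ U$ in $W^{1,2}$. By (S4) and uniform smooth approximation of $f\circ\Psi^{-1}$, the convergence can be made uniform as well. Finally, $\nabla F=0$ almost everywhere on $\{DU=0\}$ for every $f$. Together with Step~3 this gives $P_U=P_u$ up to a null set.
\end{proof}

\section{Proofs of parametrization results}\label{sec:proofs}

We keep the notation of the previous sections. By Theorem~\ref{thm:coordinates} and Lemma~\ref{lem:inverse} we have $\Sigma=\sigma\,dy$, where
\begin{equation}\label{eq:sigma}
\sigma\circ U=\frac{DU\,DU^T}{J_U}\quad\text{almost everywhere on $P_U$.}
\end{equation}
The matrix field $\sigma$ is periodic, locally integrable, symmetric and positive definite, with $\det\sigma=1$. It is independent of $u$ by Lemma~\ref{lem:independent}. Its mean has trace $2e$ and, by equivariance of $U$, commutes with a rotation of order three. Hence $\langle\sigma\rangle=eI$.

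Testing the harmonic functions $U_i$ with $\varphi\circ U$ shows that the rows of $\sigma$ are divergence free. So the rows of the symmetric field $\cof\sigma$ are curl free. Therefore there is a convex function $w$ on $\C$ with distributional Hessian
$$D^2w=S:=\frac{I+\cof\sigma}{1+e}.$$
Since $\langle S\rangle=I$, the map $\nabla w-\id$ is periodic. We add a linear function to $w$ so that its mean is zero. This determines $\nabla w$ uniquely, so $\nabla w$ is equivariant.

Let $R$ be the gradient of the Legendre transform of $w$. As $S\geq(1+e)^{-1}I$, the map $R$ is Lipschitz. It is equivariant and independent of $u$, and $DR$ is symmetric and positive semi-definite. The fibers of $R$ are the subdifferentials of $w$. In particular they are convex, and $R^{-1}=\nabla w$ almost everywhere.

\begin{lem}\label{lem:R}
We have $DR=0$ almost everywhere outside $P_R$. Almost everywhere on $P_R$,
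$$\tr DR=1+e\qquad\text{and}\qquad\frac{DR\,DR^T}{J_R}=\sigma\circ R.$$
\end{lem}

\begin{proof}
Formula \eqref{eq:inverse}, applied to the coordinate functions, gives $R_\#(\cof DR\,dz)=S\,dy$. We restrict this to the null set $\C\setminus R(P_R)$. Since $\cof DR$ is positive semi-definite, it vanishes almost everywhere outside $P_R$. On $P_R$ we get $DR=(S\circ R)^{-1}$. In an orthonormal basis in which $\sigma=\operatorname{diag}(\lambda,\lambda^{-1})$ we have
\begin{equation}\label{eq:S-inverse}
S^{-1}=\frac{1+e}{1+\lambda}\operatorname{diag}(\lambda,1),
\end{equation}
and both identities follow.
\end{proof}

\begin{prop}\label{prop:extremal}
The map $\tilde v:=\Psi^{-1}\circ R$ is the lift of a normalized energy minimizer $v$, and $v$ attains equality in \eqref{eq:bound}.
\end{prop}

\begin{proof}
For $0<\delta<1$ the maps $(1-\delta)R+\delta\id$ are equivariant homeomorphisms, and they converge uniformly to $R$ as $\delta\to0$. So $\tilde v$ descends to a map $v\colon M\to X$ which is a uniform limit of orientation preserving homeomorphisms and satisfies $v(a_i)=p_i$.

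By Lemma~\ref{lem:R} and \eqref{eq:sigma}, for all $\varphi\in C_c^\infty(\C)$,
$$\int|\nabla(\varphi\circ R)|^2\,dz=\int\sigma\nabla\varphi\cdot\nabla\varphi\,dy=\int|\nabla(\varphi\circ U)|^2\,dz.$$
Let $f$ and $\varphi_n$ be as in Theorem~\ref{thm:coordinates}. It follows that $\varphi_n\circ R\to f\circ\tilde v$ uniformly and in $W^{1,2}$.

Almost everywhere on $P_R$ define $\tau:=U^{-1}\circ R$ and $A:=(DU\circ\tau)^{-1}DR$. Then $\tau-\id$ is bounded and $\tau_\#(\det A\,dz)$ is Lebesgue measure on $P_U$. Moreover, $AA^T=\det A\cdot I$ by Lemma~\ref{lem:R} and \eqref{eq:sigma}. Passing to the limit in the chain rule for $\varphi_n$ gives
$$d(f\circ\tilde v)_z=d(f_u)_{\tau(z)}\circ A(z)$$
almost everywhere on $P_R$, and $d(f\circ\tilde v)=0$ almost everywhere outside $P_R$. Using cut-off functions, this extends to all $f\in\cA$. Thus the gradients of the functions $g\circ v\circ q$, for $1$-Lipschitz $g$, have the common majorant $1_{P_R}\sqrt{\det A}\cdot(g_u\circ q\circ\tau)\in L^2_{\rm loc}$. Hence $v\in\Lambda(X)$. Since $A$ is conformal, $v$ is infinitesimally isotropic, so it is an energy minimizer by Corollary~\ref{cor:minimizers}.

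Finally, $P_v=P_R$ up to a null set, and $2=\langle\tr DR\rangle=(1+e)\langle1_{P_R}\rangle$. This is equality in \eqref{eq:bound}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:canonical}]
Let $u$ be any normalized energy minimizer and $U=\Psi\circ\tilde u$. Since $U-\id$ is periodic, the complex derivatives of $U$ satisfy
\begin{equation}\label{eq:means}
\langle U_z\rangle=1,\qquad\langle|U_z|^2-|U_{\bar z}|^2\rangle=1,\qquad\langle|U_z|^2+|U_{\bar z}|^2\rangle=e.
\end{equation}
As $U_z$ vanishes outside $P_u$, the Cauchy--Schwarz inequality gives
$$1\leq\langle1_{P_u}\rangle\cdot\langle|U_z|^2\rangle=\Big(1-\frac{|Z(u)|}{|M|}\Big)\cdot\frac{1+e}{2}.$$
This is \eqref{eq:bound}. In view of Proposition~\ref{prop:extremal}, it remains to show that equality implies $U=R$.

In the case of equality, $U_z=(1+e)/2$ almost everywhere on $P_u=P_U$. This means that $DU$ is symmetric with trace $1+e$, and it is positive definite because $J_U>0$. Comparing \eqref{eq:sigma} with \eqref{eq:S-inverse} we find $DU=(S\circ U)^{-1}$ on $P_U$. By \eqref{eq:inverse}, the distributional derivative of $U^{-1}$ is $S$. Both $U^{-1}$ and $\nabla w$ are equivariant, so they agree almost everywhere. Hence $U=R$, and thus $DU=DR$, almost everywhere on $P_U$. It follows that $P_U\subset P_R$ up to a null set. Since $\langle1_{P_U}\rangle=\langle1_{P_R}\rangle$, the two sets agree up to a null set. Outside them both derivatives vanish. Therefore $U=R$.
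\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
Let $h$ and $r$ be the maps induced by $\Psi^{-1}$ and $R$. Then $u_X=h\circ r$. For $1$-Lipschitz $g\colon X\to\R$, the function $g\circ q\circ\Psi^{-1}$ is in $W^{1,1}_{\rm loc}$ by Theorem~\ref{thm:coordinates}. By \eqref{eq:inverse}, its gradient is bounded by the locally integrable function $(|DU|\,(g_u\circ q)/J_U)\circ U^{-1}$. So $h\in N^{1,1}(M,X)$. If $M=\Delta$, then equivariant homeomorphisms preserve $\Delta$, and hence so does $R$. Thus $r=R|_\Delta$, which has the stated properties.
\end{proof}

For Theorem~\ref{thm:unique} we need the following result. For surfaces without boundary it is due to Meier and Rajala \cite[Theorem 1.8]{MR26}. A proof is given in the appendix.

\begin{prop}\label{prop:MR}
Let $u\in\Lambda(X)$ and let $P\subset M$ be a $\sigma$-compact set outside of which $g_u=0$ almost everywhere. Then almost every curve in $X$ has zero length in $X\setminus u(P)$.
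\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
We first show that (i) implies (ii). Put $u:=u_X$ and suppose $|Z(u)|>0$. Identify $M$ conformally with $\overline D$ or the Riemann sphere. Choose a small disc $B\subset\C$, with closure in the interior of $M$, such that both $E:=B\cap Z(u)$ and $M\setminus(\overline B\cup Z(u))$ have positive measure. Let $\phi$ be a quasiconformal homeomorphism of $M$ with $\phi_{\bar z}=\frac12 1_E\,\phi_z$. Then $u\circ\phi^{-1}$ is infinitesimally isotropic, hence an energy minimizer. By (i) there is a conformal diffeomorphism $m$ such that $\psi:=m\circ\phi$ satisfies $u\circ\psi=u$.

Almost every point outside $Z(u)$ is a whole fiber of $u$, and is therefore fixed by $\psi$. Since $\psi$ is conformal outside $\overline B$, it is the identity there. In particular $m$ preserves orientation, so $\psi_{\bar z}=\frac121_E\,\psi_z$. As $\psi-\id$ has compact support, we have $\int\psi_{\bar z}=0$ and $\int|\psi_z-1|^2=\int|\psi_{\bar z}|^2$. Thus $\int_E\psi_z=0$ and
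$$\int_E\big(1+|\psi_z|^2\big)=\int_E|\psi_z-1|^2\leq\frac14\int_E|\psi_z|^2,$$
which is impossible.

Next, assume (ii) and put $u:=u_X$. Then $e=1$, so $U_{\bar z}=0$ by \eqref{eq:means}. Hence $U=\id$, and $u$ is a homeomorphism with lift $\Psi^{-1}$. In view of \eqref{eq:isotropic} and Theorem~\ref{thm:NR}, (iii) will follow once we show that $\MOD(u\circ\Gamma)\leq2\MOD(\Gamma)$ for every $\Gamma$.

Let $P$ be a $\sigma$-compact set of full measure in $M\setminus Z(u)$ which is a countable union of sets on which $u$ is Lipschitz. For a Borel function $\beta$ on $M$ define $\beta^\sharp:=\sqrt2\,(\beta/g_u)\circ u^{-1}$ on $u(P)$ and $\beta^\sharp:=0$ elsewhere on $X$. The area formula \cite{Kir94} and \eqref{eq:John} give
\begin{equation}\label{eq:sharp}
\int_X(\beta^\sharp)^2\,d\hm^2\leq2\int_M\beta^2.
\end{equation}
We claim that $|\nabla(g\circ u)|^\sharp$ is a weak upper gradient of $g$ for every Lipschitz function $g$ on $X$. By \cite[Proposition 4.3]{LW17} and its real valued counterpart, almost all of $P$ is covered by compact sets $K_j\subset P$ relative to which $u$ is metrically differentiable and $g\circ u$ is differentiable at every point. By \eqref{eq:isotropic}, the pointwise Lipschitz constant of $g|_{u(K_j)}$ is at most $|\nabla(g\circ u)|^\sharp$. So if $\gamma$ is parametrized by arc length, then $|(g\circ\gamma)'|\leq|\nabla(g\circ u)|^\sharp\circ\gamma$ almost everywhere on $\gamma^{-1}(u(K_j))$. Proposition~\ref{prop:MR}, applied to $\bigcup_jK_j$, proves the claim.

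Let $\Theta_n$ be as in Lemma~\ref{lem:independent}. The operator norms of $D(\Theta_n\circ\tilde u)$ descend to functions $\beta_n$ on $M$ which converge to $1$ in $L^2$. Let $k\colon M\to\R$ be $1$-Lipschitz. The functions $k\circ q\circ\Theta_n$ descend to Lipschitz functions $g_n$ on $X$. They converge uniformly to $k\circ u^{-1}$ and satisfy $|\nabla(g_n\circ u)|\leq\beta_n$. By the claim, \eqref{eq:sharp} and Fuglede's lemma, $1^\sharp$ is a weak upper gradient of $k\circ u^{-1}$. Taking countably many distance functions $k$, we see that it is a weak upper gradient of $u^{-1}$. Hence, if $\rho$ is admissible for $\Gamma$, then $\rho^\sharp=(\rho\circ u^{-1})\cdot1^\sharp$ is weakly admissible for $u\circ\Gamma$. Now \eqref{eq:sharp} gives the desired inequality.

Assume (iii). Let $k\colon M\to X$ be quasiconformal and let $u$ be an energy minimizer. By \eqref{eq:isotropic} and Theorem~\ref{thm:NR}, applied first to $u$ and then to $k^{-1}\circ u\colon M\to M$, the latter map is Sobolev and has bounded distortion. We normalize it and lift it to $\C$. The lift is monotone and of degree one, so its Jacobian is non-negative by (S3). Being quasiregular and monotone, it is a quasiconformal homeomorphism. This gives (iv).

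Finally, assume (iv) and let $u$ be an energy minimizer, quasiconformal with constant $K$. Let $Q$ be a square in a face of $M$ and let $\Gamma$ be the family of segments crossing $Q$ parallel to a fixed side. If $\rho$ is admissible for $u\circ\Gamma$, then by \eqref{eq:isotropic} and the area formula,
$$|Q|\leq\Big(\int_Q(\rho\circ u)\,g_u\Big)^2\leq|Q\setminus Z(u)|\cdot\frac4\pi\int_X\rho^2\,d\hm^2.$$
Since $\MOD(u\circ\Gamma)\leq K$, we get $|Q|\leq\frac{4K}{\pi}|Q\setminus Z(u)|$. So $Z(u)$ has no density points and $|Z(u)|=0$. Thus every normalized energy minimizer maximizes $|Z(u)|$, and (i) follows from Theorem~\ref{thm:canonical}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qs}]
The conformal identification of $M$ with $\overline D$ or $S^2$ is quasisymmetric, so we may work with these models. Suppose that $X$ is quasiconformally equivalent to $M$ and that $k\colon M\to X$ is quasisymmetric. Since $\hm^2(X)<\infty$, Tyson's theorem \cite{Tys00} gives $\MOD(\Gamma)\leq K\MOD(k\circ\Gamma)$ for some $K$ and all curve families in the interior of $M$. Every energy minimizer $u$ is quasiconformal by Theorem~\ref{thm:unique}. So $u^{-1}\circ k$ is a quasiconformal, and hence quasisymmetric, homeomorphism of $M$. Thus $u$ is quasisymmetric. Uniqueness follows from Theorem~\ref{thm:unique}.

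Conversely, suppose that all energy minimizers are quasisymmetric. By Theorem~\ref{thm:unique} it suffices to show that $Z:=Z(u_X)$ is a null set. Otherwise we may assume that $0$ is a density point of $Z$. Choose annuli $A_j=\{r_j<|z|<2r_j\}$ with $r_{j+1}<r_j/4$ and $r_1<1/4$, each meeting $Z$ in positive measure. The Beltrami coefficient $\mu:=\sum_j(1-1/j)1_{A_j\cap Z}$ defines a conformal structure on $M\setminus\{0\}$. The annuli between the $A_j$ have moduli bounded from below, so $0$ is a puncture for this structure. Hence there is a homeomorphism $\phi$ of $M$ which is locally quasiconformal away from $0$, with coefficient $\mu$.

The map $u_X\circ\phi^{-1}$ is continuous, is locally Sobolev away from one point, and has the same energy as $u_X$. So it is an energy minimizer. Both it and $u_X$ are then quasisymmetric, and hence so is $\phi$. This contradicts $\|\mu\|_\infty=1$.
\end{proof}

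\section{Appendix}

The following argument is that of Meier and Rajala \cite{MR26}, arranged so that it covers boundary points.

\begin{proof}[Proof of Proposition~\ref{prop:MR}]
Let $X_1$ be the set of points $x\in X$ for which there is a $1$-Lipschitz curve $\gamma\colon[-\varepsilon,\varepsilon]\to X$ with $\gamma(0)=x$ and
$$d(\gamma(a),\gamma(b))\geq\tfrac12(b-a)\quad\text{whenever $a\leq0\leq b$.}$$
By \cite[Theorem 2]{Kir94}, a curve parametrized by arc length lies in $X_1$ at almost every time. Almost every curve has zero length in a given $\hm^2$-null set, so it suffices to prove that $\hm^2(X_1\setminus u(P))=0$.

Let $x$ and $\gamma$ be as above. Let $C_s$ be the closure of the component of $B(x,s)$ containing $x$. Since $X\setminus\{x\}$ is path connected, for small $s$ the points $\gamma(\pm\varepsilon)$ lie in the same component $\Omega$ of $X\setminus C_s$. The frontier of $\Omega$ in $X$ is connected because $X$ is unicoherent, and it consists of points at distance $s$ from $x$. It contains points $\gamma(a)$ and $\gamma(b)$ with $a\leq-s$ and $b\geq s$, so its diameter is at least $s$. Its preimage under the monotone map $u$ is a continuum in the level set $\{F=s\}$ of the function $F:=d(x,u(\cdot))$.

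Let $g\in L^2(M)$ be an upper gradient of $u$. By the coarea formula for continuous Sobolev functions \cite{MSZ03}, almost every level set of $F$ has finite length. Continua of finite length are connected by rectifiable arcs, so $\int_{\{F=s\}}g\,d\hm^1\geq s$ for almost every small $s$. Put $\nu:=u_\#(g\,g_u\,dz)$. Using the coarea formula again, we get for all small $r$
$$\nu(B(x,r))\geq\int_{\{F<r\}}g\,|\nabla F|\geq\frac{r^2}{2}.$$
The measure $\nu$ is finite and vanishes on $X\setminus u(P)$. The $5r$-covering lemma and outer regularity of $\nu$ now give $\hm^2(X_1\setminus u(P))=0$.
\end{proof}

\end{document}
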